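\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fk}{\mathfrak}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\bB}{\mathbf B}
\newcommand{\bM}{\mathbf M}
\newcommand{\bh}{\mathbf h}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Maximal principal specializations of Schubert polynomials]{Limit shapes for maximal principal specializations of Schubert polynomials}
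\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stanley asked how fast the largest principal specialization $\nu_w:=\fk S_w(1,\dots,1)$ grows with the size of $w$, and what the maximizing permutations look like.
We show that the growth rate is the maximum of an explicit concave functional, whose integrand comes from Brownian motion in a tube attached to a half-space.
We prove that all asymptotically maximizing permutations converge to one permuton, so that every pattern has a limiting density in them, and that uniformly random reduced bumpless pipe dreams have a limit shape.
The main step is a conservation law which allows locally reduced pieces to be assembled into a nearly reduced whole.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Schubert polynomial} $\fk S_w$ of Lascoux and Sch\"utzenberger represents the cohomology class of the Schubert variety indexed by $w\in S_n$.
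Its \emph{principal specialization} $\nu_w:=\fk S_w(1,\dots,1)$ counts the reduced bumpless pipe dreams (BPDs) of $w$ \cite{LLS21}.
Weigandt \cite{Wei18}, Gao \cite{Gao21} and Dennin \cite{Den25} bounded $\nu_w$ in terms of the number $p_u(w)$ of occurrences of each pattern $u$ in $w$.
These bounds leave open which mixture of patterns makes $\nu_w$ as large as possible.

\begin{question}[Stanley \cite{Sta17}]
\label{q:stanley}
Does $n^{-2}\log\max_{w\in S_n}\nu_w$ converge, and to what?
What do the maximizing permutations look like when $n$ is large?
\end{question}

Merzon and Smirnov \cite{MS16} proposed that the maximizers are layered, and Morales, Pak and Panova \cite{MPP19} found the growth rate among layered permutations.
Anderson, Panova and Petrov \cite{APP26} refuted this proposal at $n=17$.
From simulations, they conjectured that a uniformly random reduced BPD has a limit shape and that its permutation has a limit permuton.
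Such a permuton is known for $\beta$-Grothendieck polynomials at $\beta=1$ \cite{MPPY25}, where pipes may cross repeatedly.
The difficulty in the Schubert case is that being reduced is not a local condition.

In this paper, we answer Question \ref{q:stanley} and prove that both conjectured limits exist.
The answer involves the following function.
On $\R^3$, let $x$ be the first coordinate and $r$ the distance to the $x$-axis.
For $0<R<2$, join the half-space $\{x<0\}$ to the tube $\{x>0,\ r<2\}$ through the aperture $\{x=0,\ r<R\}$.
Start a Brownian motion at $(x,0,0)$.
Let $p_R(x)$ be the probability that it hits the side of the tube if it is reflected off the plate $\{x=0,\ r\geq R\}$.
Let $l_R(x)$ be the expectation of $\log(r/2)$ at its first contact with the plate or the side of the tube.
For $\xi\in\R$, set
\begin{equation}
\label{eq:param}
\rho_1:=p_R(\xi-1),\qquad \rho_2:=p_R(-\xi),\qquad H:=l_R(-\xi),\qquad V:=l_R(\xi-1).
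\end{equation}
We will see that $(R,\xi)\mapsto\rho=(\rho_1,\rho_2)$ is a diffeomorphism onto an open set $\cE\subset(0,1)^2$, and that there is a function $\sigma$ on $\cE$ with
\[
d\sigma=-H\,d\rho_1-V\,d\rho_2,\qquad \lim_{\rho\to(0,0)}\sigma(\rho)=0.
\]
Let $\bar\sigma$ be the least continuous concave function on $[0,1]^2$ that is at least $\sigma$ on $\cE$ and vanishes at $(1,1)$.
Call a Lipschitz function $h(s,t)$ on $Q:=[0,1]^2$ \emph{admissible} if $\nabla h\in[0,1]^2$ and $h=st$ on $\partial Q$.

\begin{theorem}
\label{thm:rate}
We have
\[
\lim_{n\to\infty}\frac1{n^2}\log\max_{w\in S_n}\nu_w
=\kappa:=\max_{h\text{ admissible}}\iint_Q\bar\sigma(\nabla h)\,ds\,dt,
\]
and the maximum on the right is attained by a unique function $h_\star$.
\end{theorem}

\begin{theorem}
\label{thm:permuton}
There is a permuton $\pi_\star$ such that every sequence $w_n\in S_n$ with $\log\nu_{w_n}=\kappa n^2-o(n^2)$ converges to $\pi_\star$.
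Hence for each pattern $u\in S_k$, the density $p_u(w_n)/\binom nk$ has a limit that does not depend on the sequence.
\end{theorem}

Proposition \ref{prop:permuton} gives a formula for $\pi_\star$ in terms of $h_\star$.

\begin{theorem}
\label{thm:shape}
Let $B$ be a uniformly random reduced BPD of size $n$.
Then the rescaled height function of $B$ converges to $h_\star$ and the permutation of $B$ converges to $\pi_\star$.
Each fixed deviation has probability at most $e^{-cn^2}$ for some $c>0$ and all large $n$.

The function $h_\star$ is affine on four corner regions and smooth on the simply connected region $\cL$ between them.
Its gradient is $(1,1)$ on the southeast corner region and is bounded away from $(1,1)$ on $\cL$.
\end{theorem}

Here is an outline of the proof.
We count BPDs on a cylinder using the Toda lattice, whose scaling limit becomes Laplace's equation in $\R^3$ after a change of variables.
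This produces $\bar\sigma$ and the upper bound.
It also attaches a real label to each pipe, in such a way that the labels of two pipes dictate the direction in which they can cross.
We show that along $h_\star$ the flux of every label is conserved.
So the optimal local pieces fit together with few double crossings, and $\beta$-Grothendieck polynomials let us discard those.

Several ideas are borrowed.
The model for Theorem \ref{thm:rate} is the variational principle of Cohn, Kenyon and Propp \cite{CKP01}.
The algebra of Section \ref{sect:cyl} belongs to the theory relating quantum cohomology, the Toda lattice and $k$-Schur functions \cite{GK95,Rie03,Lam08,LT18}.
The change of variables is due to Ward \cite{War90}.
Conservation laws for six-vertex limit shapes appear in \cite{RS17}, and the linear equation used in Section \ref{sect:max} is of the kind studied in \cite{KP22}.

\section{Background \& Definitions}

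We use matrix coordinates, so the first coordinate increases to the south and the second to the east.

\subsection{Permutons}

A \emph{permuton} is a probability measure $\pi$ on $Q$ with uniform marginals.
Set $C_\pi(s,t):=\pi([0,s]\times[0,t])$ and $r_w(i,j):=\#\{a\leq i: w(a)\leq j\}$.
We write $w_n\to\pi$ if the rescaled functions $r_{w_n}$ converge to $C_\pi$.
In that case all pattern densities converge \cite{HKMRS13}, and the number of inversions satisfies
\[
\ell(w_n)/n^2\to\inv(\pi):=\tfrac12-\textstyle\int C_\pi\,d\pi.
\]
An \emph{increasing curve} is one that runs weakly from northwest to southeast.

\begin{lemma}
\label{lem:strict}
Suppose that $C_{\pi'}\leq C_\pi$, that $\inv(\pi')=\inv(\pi)$, and that $\pi'$ gives no mass to any increasing curve.
Then $\pi'=\pi$.
\end{lemma}

\begin{proof}
Put $D:=C_\pi-C_{\pi'}\geq0$.
Since $\int C_\pi\,d\pi'=\int C_{\pi'}\,d\pi$, we have $\int D\,d(\pi+\pi')=0$, so $\pi'(\{D>0\})=0$.
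Suppose $D(p)>0$.
From the southwest quadrant of $p$, remove the southwest quadrants of finitely many zeros of $D$, including one due south and one due west of $p$.
What remains is a staircase region.
Its $(\pi'-\pi)$-measure is the sum of $D$ over $p$ and the outer corners of the staircase, so its $\pi'$-measure is at least $D(p)$.
As the chosen zeros fill out a dense subset of all zeros, these regions shrink to a set on which $D>0$ outside one increasing curve.
That curve has positive mass, a contradiction.
\end{proof}

\subsection{Bumpless Pipe Dreams}

The six \emph{tiles} are the blank, the horizontal and vertical segments, the cross, and the elbows joining south to east and west to north.
A \emph{fragment} is a tiling of a rectangle in which pipes continue across interior edges.
Pipes travel north and east.
A \emph{bumpless pipe dream} of size $n$ is an $n\times n$ fragment whose south and east sides are full and whose other sides are empty.
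It is \emph{reduced} if no two pipes cross twice.
Its permutation sends the exit row of each pipe to its entry column.

The \emph{height function} $h$ of a fragment counts the pipes passing northwest of each lattice point.
Up to constants, height functions are exactly the integer functions whose increments to the south and to the east lie in $\{0,1\}$.
Where $h$ has slope $\rho$, a fraction $\rho_1$ of the vertical edges and a fraction $\rho_2$ of the horizontal edges are crossed by pipes.
The four \emph{frozen} slopes are the corners of $[0,1]^2$, and the slope $(1,1)$ consists of crosses only.

\subsection{The Sorting Rule}

Give a color to each pipe entering a fragment.
Under the \emph{sorting rule}, the two pipes at a cross tile really cross if the one coming from the west has the larger color, and otherwise bump off each other.
Fix a threshold, and let $K$ be the height function of the pipes whose colors exceed it.
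At the corners of every tile,
\begin{equation}
\label{eq:sort}
K(\mathrm{NE})=\max\{K(\mathrm{NW}),\ K(\mathrm{SE})-h(\mathrm{SE})+h(\mathrm{NE})\}.
\end{equation}
Any other way of turning crosses into bumps gives $\geq$ in place of equality.

Give color $-j$ to the pipe entering a BPD $B$ in column $j$.
The permutation produced by the sorting rule is the \emph{type} $\partial(B)$.
Let $d_B(p,p')$ be the least number of pipes crossed by the north steps of a lattice path from $p$ to $p'$ with north and east steps.

\begin{lemma}
\label{lem:sort}
\leavevmode
\begin{enumerate}
\item[(a)] If two solutions of \eqref{eq:sort} differ by at most $D$ on the south and west sides of a fragment, then they differ by at most $D$ throughout it.
\item[(b)] We have $r_{\partial(B)}(i,j)=j-d_B((n,j),(i,n))$. Any permutation obtained by turning crosses of $B$ into bumps has length at most $\ell(\partial(B))$.
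\item[(c)] Let $K_l$ be the height function of the $l$ largest colors, interpolated bilinearly. The number of crossings under the sorting rule is $\sum_l\iint\det(\nabla K_l,\nabla K_{l+1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The right side of \eqref{eq:sort} is monotone in $K$ and commutes with adding constants.
This gives (a), and shows that the permutations in (b) lie below $\partial(B)$ in Bruhat order.
Iterating \eqref{eq:sort} gives
\[
r_{\partial(B)}(i,j)=\max_{j'}\big[\min(j,j')-d_B((n,j'),(i,n))\big].
\]
The choice $j'=j$ is optimal, since from $(n,j)$ we can go east, or north, until we meet a given path from $(n,j')$.
For (c), a tile contributes $1$ to the $l$th integral if one of the $l$ largest colors crosses the next largest there, and contributes $0$ otherwise.
\end{proof}

\subsection{Grothendieck Polynomials}

A BPD has as many blanks as crosses.
Its \emph{excess} is this number minus $\ell(\partial(B))$.

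\begin{lemma}
\label{lem:excess}
At most $\binom{n^2}{e}\nu_w$ BPDs have type $w\in S_n$ and excess $e$.
\end{lemma}

\begin{proof}
By the BPD formula for the $\beta$-Grothendieck polynomial \cite{Wei21}, their number is at most the coefficient of $\beta^e$ in $\fk G^{(\beta)}_w(1,\dots,1)$.
By \cite{FK94}, this coefficient counts ordinary pipe dreams with Demazure product $w$ and $\ell(w)+e$ crosses.
Each of those is a reduced pipe dream for $w$ with $e$ crosses added.
\end{proof}

\section{Results}

\subsection{Pipes on a Cylinder}
\label{sect:cyl}

Fix $N\geq3$, $0<m<N$, and a smooth function $\theta$ on $[0,1]$.
Let $\theta_a$ be the mean of $\theta$ on $[(a-1)/N,a/N]$.
Index the columns of a cylinder by $\Z/N$ from east to west.
A \emph{state} $v$ places the pipes $1,\dots,m$ and $N-m$ holes, written $\infty$, in these columns.
We use three kinds of operators on the span of the states.
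In each, a step east by pipe $a$ has weight $e^{\theta_a}$ and a step west has weight $e^{-\theta_a}$.
\begin{enumerate}
\item $A_p$ exchanges $v_p$ and $v_{p+1}$ if $v_p<v_{p+1}$, and is zero otherwise.
\item $\bM_a$, for $a\leq m$, is a sum over the arcs $p,p+1,\dots,p'$ with $v_p>a\geq v_{p'}$ that have no interior letter in $[v_{p'},v_p]$. Each term exchanges the two end letters along the arc.
\item $\bB(u)$ is a sum over the rows of tiles with bottom $v$ in which the horizontal pipe at each cross has the larger color. Each blank has weight $u>0$.
\end{enumerate}

The $A_p$ satisfy the affine nilCoxeter relations.
For $k<N$, let $\bh_k$ be the sum of the cyclically decreasing products of $k$ of them.
Let $R_a$ be the partition with $a$ parts equal to $N-a$.
We cite two facts \cite{Lam06,Lam08,LM07}.
First, the $\bh_k$ commute.
Second, for $\lambda\subseteq R_a$ the Schur function $s_\lambda(\bh)$ is the Grassmannian element of shape $\lambda$, plus terms that begin by applying one of $A_1,\dots,A_{N-1}$.
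Those terms kill $v_\emptyset:=(\infty,\dots,\infty,m,\dots,1)$.
Hence $v_\lambda:=s_\lambda(\bh)v_\emptyset$ is the weighted state obtained by moving the $i$th last letter of $v_\emptyset$ west by $\lambda_i$ places for each $i$, and $v_\lambda=0$ if $\lambda$ has more than $m$ parts.

\begin{lemma}
The operators $\bM_a$ and $\bB(u)$ commute with $\bh_1=\sum_pA_p$.
\end{lemma}

\begin{proof}
Consider a term of $\bM_a$ exchanging letters $j>i$.
It commutes with $A_p$ unless $A_p$ swaps one of these letters with a letter in $[i,j]$.
If that letter is a third one, both products vanish.
Otherwise a nonzero product returns the original state.
Such terms number the ascents across $a$ in one order and the descents across $a$ in the other, and on a circle these counts agree.

Now let $T$ be the operator of two adjacent tiles with fixed colors on the outer west and east edges.
Weight a blank by $u_1$ in the west tile and by $u_2$ in the east tile.
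There are eight cases according to which of the three incoming edges are empty.
In each, inspection gives $A_pT-TA_p=(\partial_{u_2}-\partial_{u_1})T$ at $u_1=u_2$.
The right sides telescope around the cylinder, as in \cite{Sut70}.
\end{proof}

The matrix $\bh_1$ is irreducible, since its graph is that of the multispecies exclusion process on a ring.
So it has a positive left eigenvector $\chi$, unique up to scale.
This vector is invariant under rotation, and $\chi\circ\mathbf X=\ev{\mathbf X}\chi$ for a scalar $\ev{\mathbf X}$ whenever $\mathbf X$ commutes with $\bh_1$.
Set
\[
\Lambda_N(\theta):=\tfrac1N\log\ev{\bB(u)}.
\]
As $\ev{\bB(u)}$ is a spectral radius, $\Lambda_N$ is convex in $\theta$.
It is also $1$-Lipschitz in the supremum norm, because the pipes in a row take at most $N$ steps in total.

For $\tau\geq0$, let $\ev{\cdot}_\tau$ be the specialization $h_k\mapsto\sum_j\ev{\bh_{k-j}}(N\tau)^j/j!$.
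Let $R_{a,k}$ be $R_a$ with $k$ boxes removed from its last row.
Put $\Delta_a:=\ev{s_{R_a}}_\tau$, so that $\Delta_0=\Delta_N=1$, and define
\[
W_a:=\frac{\log\Delta_a-a\sum_{b\leq m}\theta_b}{N^2},\qquad
q_a:=\frac{\Delta_{a-1}\Delta_{a+1}}{\Delta_a^2},\qquad
P_a:=\sum_k\frac{\ev{s_{R_{a,k}}}_\tau}{\Delta_a}u^{N-a-k}.
\]
Finally, let $X_a:=N\partial_\tau W_a$ and $x_a:=X_a-X_{a-1}$.

\begin{proposition}
\label{prop:toda}
\leavevmode
\begin{enumerate}
\item[(a)] For $0<a<N$ and $\tau>0$,
\begin{equation}
\label{eq:toda}
-\partial_\tau^2W_a=q_a=\exp N^2(W_{a+1}-2W_a+W_{a-1}).
\end{equation}
Moreover $X_a\geq0$, and $q_a\leq a(N-a)/(N\tau)^2$ with asymptotic equality as $\tau\to\infty$.
\item[(b)] We have $W_a(0)=-\int_0^{a/N}\theta$ for $a\leq m$, and $W_a(0)=-\infty$ for $m<a<N$. Also $W_0\equiv0$ and $W_N\equiv W_m(0)$.
\item[(c)] At $\tau=0$, $\ev{\bM_a}=X_a$ and $\ev{\bB(u)}=P_m$.
\item[(d)] At $\tau=0$, we have $P_0=u^N$, $P_{m-1}\leq(u+X_{m-1})P_m$,
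\[
P_1=Nu^N\int_0^\infty e^{-Nu\tau}\frac{\Delta_1(\tau)}{\Delta_1(0)}\,d\tau,
\]
and $P_{a-1}=(u-x_a)P_a+q_aP_{a+1}$ for $0<a<m$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\ev{s_\lambda}_0=\chi(v_\lambda)/\chi(v_\emptyset)\geq0$.
For $a\leq m$, the state $v_{R_a}$ is a rotation of $v_\emptyset$ in which pipes $1,\dots,a$ have moved $N-a$ steps west and the others $a$ steps east.
This gives (b).
From that state, $\bM_a$ has a single move, which leads to $v_{R_{a,1}}$.
When $a=m$, only pipe $m$ can move under $\bB(u)$, which leads to the states $v_{R_{m,k}}$.
This gives (c).

By the branching rule, $\ev{s_\lambda}_\tau$ is a polynomial of degree $|\lambda|$ with nonnegative coefficients for $\lambda\subseteq R_a$.
So $\log\Delta_a$ is a convex function of $\log\tau$ with slope in $[0,a(N-a)]$.
Define a linear functional by $F(y^j):=\ev{h_{N-1-j}}_\tau$.
Then $\partial_\tau F(f)=NF(yf)$, and by the Jacobi--Trudi formula the Hankel determinants of $F$ are $(-1)^{\binom a2}\Delta_a$.
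The Desnanot--Jacobi identity gives \eqref{eq:toda}, and the rest of (a) follows.

Let $f_a$ be the monic orthogonal polynomials of $F$.
They satisfy
\[
yf_{a-1}=f_a+x_af_{a-1}-q_{a-1}f_{a-2},\qquad \partial_\tau f_{a-1}=Nq_{a-1}f_{a-2}.
\]
Jacobi--Trudi also shows that $P_a=u^NF(f_{a-1}/(u-y))/F(f_{a-1}^2)$, expanded in powers of $y$.
This yields the formula for $P_1$, the recurrence, and $\partial_\tau P_m=N((u-x_m)P_m-P_{m-1})$.
Since $\Delta_mP_m$ increases with $\tau$, the inequality in (d) follows.
\end{proof}

In the next two lemmas, $\theta$ is fixed and $m/N$ stays in a compact subset of $(0,1)$.
The constants $C$ do not depend on $N$.

\begin{lemma}
\label{lem:apriori}
For $0<a<m$, put $d_a:=\min(a,m-a)/N$.
Then $q_a(\tau)\geq q_a(0)(1+C\tau/d_a)^{-2}$.
At $\tau=0$ we have
\[
x_{a+1}-x_a\geq-\frac{C}{Nd_a},\qquad X_a,X_m\leq CN,\qquad |x_a|\leq\frac C{d_a}.
\]
\end{lemma}

\begin{proof}
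The numbers $q_b(0)=\exp N(\theta_b-\theta_{b+1})$ sample a positive function of bounded $C^2$ norm.
So there is a quadratic $A$ with $A''=-2K$ and $K\leq C^2/d_a^2$ such that $A(0),A(m/N)\leq0$ and $A(b/N)\leq q_b(0)$, with equality at $b=a$.
Where $A(b/N)>0$, put $f_b:=\log\big(q_b(1+\sqrt K\tau)^2/A(b/N)\big)$.
This is nonnegative at $\tau=0$.
It is also nonnegative in the limit $\tau\to\infty$, since $A(c)\leq Kc(1-c)$ on $[0,m/N]$.
At a negative minimum we would have, with $q_0:=0$,
\[
\partial_\tau^2f_b=N^2(2q_b-q_{b-1}-q_{b+1})-\frac{2K}{(1+\sqrt K\tau)^2}\leq\frac{2K(e^{f_b}-1)}{(1+\sqrt K\tau)^2}<0.
\]
Hence $f_a\geq0$, which is the first claim.
Differentiating it at $\tau=0$ gives the second.

Take a closed walk of $k$ moves of $\bM_m$ in which pipe $a$ winds $\lambda_a$ times.
The total displacement $N\sum\lambda_a$ is $k$ plus the number of crossings, and there are $\sum_{a<b}|\lambda_a-\lambda_b|\leq m\sum\lambda_a$ crossings.
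So the displacement is at most $kN/(N-m)$, and the walk has weight at most $C^k$.
Each state has at most $m$ moves, so $X_m\leq CN$.
The lower bound on second differences then gives $X_a\leq X_m+Cm$.
Summing $x_b$ over about $Nd_a/2$ indices on either side of $a$ bounds $|x_a|$.
\end{proof}

\begin{lemma}
\label{lem:harnack}
Rearranging $D$ consecutive letters of a state changes $\log\chi$ by at most $CD^2\log(2N/D)$.
Deleting any $D$ letters and reinserting them elsewhere changes it by at most $CND\log(2N/D)$.
\end{lemma}

\begin{proof}
Within the window, the letters at most $a$ can be brought to the front by $d\leq D^2$ adjacent swaps.
By the hook length formula, this can be done in at least $d!/D^d$ orders.
Each swap is a term of $\bM_a$, its reverse is a term of $\bh_1$, and both operators have eigenvalue at most $CN$.
So $\chi$ changes, up or down, by a factor of at most $(CND)^d/d!$.
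We can sort the window by separating the holes and then repeatedly splitting at the median.
The costs have the stated sum.
The second kind of move is a product of $O(N/D)$ rearrangements of windows of length $2D$.
\end{proof}

\subsection{A Branched Solid}

For $\alpha>0$ and $\xi\in\R$, consider the strip $0<\im\zeta<2$ together with the function
\[
z=x+ir:=\xi+\zeta-\frac{4\alpha}\pi\coth\frac{\pi\zeta}4.
\]
The \emph{wall} is the line $\im\zeta=2$, where $r=2$.
The \emph{first} and \emph{second axes} are the rays $\zeta>0$ and $\zeta<0$, each of which $x$ maps bijectively to $\R$.
The \emph{plate} is the segment $\re\zeta=0$, where $x=\xi$.
There are two \emph{tube ends} at $\re\zeta=\pm\infty$ and a \emph{free end} at $\zeta=0$.

Following the boundary shows that $z$ maps the half $\re\zeta>0$ onto the meridian section of a solid, namely the half-space $x<\xi$ joined to a tube of radius $2$.
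For $\alpha<1$ this is a translate of the solid in the introduction, with
\[
R=\tfrac4\pi\big(\arcsin\sqrt\alpha+\sqrt{\alpha(1-\alpha)}\big).
\]
The derivative $z'$ then has one zero, or \emph{branch point}, which lies over the rim $z_*:=\xi+iR$.
For $\alpha=1$ there is a double branch point on the wall.
For $\alpha>1$ there are two on the wall, and the tube protrudes into the half-space by a length that tends to infinity with $\alpha$.

Put $q:=r^2/4$ and ${\star}(f\,dx+g\,dr):=\frac r2(g\,dx-f\,dr)$.
Call $U$ \emph{harmonic} if $d{\star}dU=0$.
This is Laplace's equation for rotationally symmetric functions on $\R^3$.
In the coordinate $\zeta$ it reads $\operatorname{div}(r\nabla U)=0$, so it is smooth at the branch points.
Bounded solutions extend smoothly across the axes.
We use the following objects.
\begin{enumerate}
\item $\omega_p$ is harmonic measure on the wall as seen from $p$, and $\Theta(p)$ is its total mass. The function $\Theta$ is even across the plate and tends to $0$ at the free end.
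\item $L$ is odd across the plate. On the half $\re\zeta>0$, it is the expected exit value of $\log(r/2)$ minus $\log(r/2)$. It is positive there and vanishes on the wall.
\item $o$ is the point $x=0$ of the first axis, and $[u]$ is the point $x=u$ of the second.
\item $G$ is the Green function with pole $G\sim1/|z|$ at $o$. It vanishes on the wall and at the ends.
\end{enumerate}
Set $\rho_1:=\Theta[1]$ and $\rho_2:=\Theta(o)$.
Let $H$ and $V$ be the values of $\Psi:=L+\log(r/2)$ at $o$ and at the mirror image of $[1]$.
These definitions agree with \eqref{eq:param}.
At the free end,
\[
G=(1-\rho_2)|z|^{-1}+O(|z|^{-2}),\qquad \Psi=\log\tfrac12(|z|-x)+o(1).
\]
When $\alpha<1$ we also allow the wall to be \emph{bent} into the curve $r=2+b(x)$, with $b$ small, smooth and compactly supported.
Nearby surfaces agree outside a compact set, so $G$, $\Theta$ and their expansions at the ends depend smoothly on all parameters.

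Near a zero at which its gradient vanishes, a nonzero harmonic function has sectors of alternating sign.
There are at least four at an interior point, three on an axis, and two on the wall.

\begin{lemma}
\label{lem:potential}
Suppose that the wall is straight.
\begin{enumerate}
\item[(a)] $\Theta$ has no critical points, even on the axes.
\item[(b)] The density $d\omega_{[1]}/d\omega_o$ is strictly monotone along the wall.
\item[(c)] For $\alpha\leq1$, we have $\Theta\leq R/|z-\xi|$ in the half-space and $1-\Theta\leq R/|z-\xi|$ in the tube.
\item[(d)] Define coordinates $\lambda,\nu$ by $x-\xi=R\lambda\nu$ and $r^2=R^2(1+\lambda^2)(1-\nu^2)$. As $\alpha\to0$, we have $\Theta\to\frac12+\frac1\pi\arctan\lambda$ and $L-\artanh\nu\to0$, locally with all derivatives.
\end{enumerate}
\end{lemma}

\begin{proof}
By the maximum principle, each set $\{\Theta>y\}$ is connected and reaches the wall, and each set $\{\Theta<y\}$ is connected and reaches the free end.
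At a critical point, a loop joining two sectors of one sign would enclose a sector of the other.
This proves (a).

Let $\tilde G$ be the Green function with pole at $[1]$.
If the density in (b) took a value $y$ twice, then $\tilde G-yG$ would have sectors of both signs at two points of the wall.
Its positive set is connected to $[1]$ and its negative set to $o$, so a positive path and a negative path would have to cross.

Part (c) follows by comparison, as $R/|z-\xi|$ has zero normal derivative on the plate.
The functions in (d) solve the same problems for a plane with a circular hole.
Part (c) identifies the limit of $\Theta$.
The difference $\artanh\nu-L$ is the harmonic extension of its values on the wall, and Brownian motion started within $O(R)$ of the aperture hits the plate before distance $1$ with probability tending to $1$.
\end{proof}

We now use $G$ as a coordinate.
The wall may be bent.
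Put $\tau:=G$, and define $c$ by $dc={\star}dG$ with $c=0$ on the part $x>0$ of the first axis.
Then $c=1$ on the rest of that axis and $c=\rho_2$ on the second axis.
On the wall, $dc=\omega_o$ and $c$ runs from $0$ to $\rho_2$.
Set
\[
\Lambda(u):=\lim_{y\to\infty}\Big((1-\rho_2)\log y-\int_u^yG[x]\,dx\Big).
\]
The form $x\,d\tau+\log q\,dc$ is closed.
Let $\Phi$ be its primitive with $\Phi[x]=xG[x]-\Lambda(x)$.
The \emph{field} of the surface is the function $\theta(c):=-\Phi$ on the wall.
It satisfies $\theta'=-\log q$, and we extend it to $[0,1]$ by a constant.

\begin{lemma}
\label{lem:hodograph}
The map $(c,\tau)$ is a diffeomorphism onto $(0,1)\times(0,\infty)$ minus a slit $\{\rho_2\}\times(0,\tau_*]$.
The function $W(c,\tau):=\int_0^c\Phi\,dc$ has these properties.
\begin{enumerate}
\item[(a)] $W_{\tau\tau}=-q$, and $W_{cc}$ is $\log q$ plus a nonpositive mass on the slit. For $\tau>0$, $q$ is continuous, is $O(\tau^{-2})$, and vanishes on the slit and the sides.
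\item[(b)] $W$ increases with $\tau$. As $\tau\to0$ it tends to $-\int_0^c\theta$ for $c\leq\rho_2$, and to $-\infty$ for $\rho_2<c<1$. Also $W(1,\tau)=W(\rho_2,0)$.
\item[(c)] If the wall is straight, then $\theta\equiv H$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $(c,\tau)$ is locally quasiregular, hence open and discrete with local degrees of one sign \cite{AIM09}.
The boundary traces the half-strip once, with an excursion along the slit coming from the second axis.
So the map is a homeomorphism onto the slit half-strip, and $G$ has no interior critical points.
It also follows that $G$ is unimodal on the second axis.

In the new coordinates ${\star}dU=U_\tau\,dc-qU_c\,d\tau$.
Since ${\star}dx=-dq$, we get $x_\tau=-q_c$.
This holds weakly across the slit, where $q=0$, and integrates to $W_{\tau\tau}=-q$.
The jump of $\Phi$ across the slit is $\int x\,dG=-\int(G-\tau)\,dx\leq0$.
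The bound on $q$ comes from $G\leq1/|z|$.
Since $W_\tau\to0$ as $\tau\to\infty$, we see that $W$ increases with $\tau$ and that $W(1,\tau)$ is constant.

At the free end, write $c=\rho_2+(1-\rho_2)c'$.
The expansion of $G$ gives
\[
\Phi=(1-\rho_2)\Big(1-\log|z|+\int_0^{c'}\log\big(|z|^2y(1-y)\big)\,dy\Big)+o(1).
\]
The main term has mean zero in $c'$, and its integral over each proper initial interval tends to $-\infty$.
This gives (b).
It also vanishes at $c'=1/2$, so integrating $d\Phi$ along the plate gives $\theta=\int\log q\,dc$.
By reflection, $2\,dc$ on the plate is harmonic measure from $o$ in the half $\re\zeta>0$.
This gives (c).
\end{proof}

\subsection{The Free Energy}

\begin{proposition}
\label{prop:limit}
Let $\theta$ be the field of one of these surfaces.
If $N\to\infty$ and $m/N\to\rho_2$, then $\Lambda_N(\theta)\to\Lambda(u)$.
\end{proposition}

\begin{proof}
\emph{Step 1: $W_a(\tau)-W(a/N,\tau)\to0$, locally uniformly for $\tau>0$.}
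Fix $\delta,\eps>0$.
By Lemma \ref{lem:hodograph}(a), $W(a/N,\tau)$ satisfies \eqref{eq:toda} on $\tau\geq\delta$ up to an error that is both $o(1)$ and $O(\tau^{-2})$.
So for large $N$, adding $\eps\sqrt\tau$ gives a strict supersolution and subtracting it gives a strict subsolution.
Both $W$ and $W_a$ grow logarithmically.
Looking at the maximum of a difference now gives
\[
W_a(\tau)\leq W(a/N,\tau+\delta)+\eps\sqrt{\tau+\delta}+o(1).
\]
For the other direction, fix $\delta'>0$.
Proposition \ref{prop:toda}(a) gives $W_a(\delta')\geq W_a(0)$ for $a\leq m$, and $W_a(\delta')\geq W_m(0)-C(a-m)(N-a)/N^2$ for $a\geq m$.
By Lemma \ref{lem:hodograph}(b) and Dini's theorem, $W(a/N,\delta)\leq W_a(\delta')+\eps$ for all $a$ once $\delta$ is small and $N$ is large.
The same comparison then gives $W_a(\tau+\delta')\geq W(a/N,\tau)-\eps\sqrt\tau-\eps$ for $\tau\geq\delta$.

\emph{Step 2: $x_a(0)-x(a/N,0)\to0$, locally uniformly for $0<a/N<\rho_2$.}
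Let $c_0=a/N$, and work in a small box $|c-c_0|\leq\gamma$, $0\leq\tau\leq\gamma$ in which $W$ is smooth.
By monotonicity in $\tau$, Step 1 holds uniformly there.
Put $f:=(c-c_0)^2+C\tau(2\gamma-\tau)$ with $C>\sup q$.
For small $\eps$ and large $N$, the functions $W\pm\eps f$ are a supersolution and a subsolution that enclose the discrete solution on the boundary of the box, and hence inside it.
All three agree at $(c_0,0)$, so $X_a(0)/N-W_\tau(c_0,0)\to0$.
These functions of $c_0$ are uniformly semiconvex by Lemma \ref{lem:apriori}, so their derivatives converge too.

\emph{Step 3: the first term of the recurrence.}
We have $N(W_{a+1}-W_a)-NW_1=\frac1N\sum_{b\leq a}\log q_b$.
By our two bounds on $q_b$, this is uniformly small when $a/N$ is small.
So $NW_1(\tau)\to\Phi(0,\tau)$.
These functions increase, and grow at most logarithmically, so Laplace's method applies to $P_1$.
As $\Phi_\tau=x$, it gives
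\[
\tfrac1N\log P_1\to\log u+\int_u^\infty G\,dx,
\]
with the integral taken along the first axis.

\emph{Step 4: the remaining terms.}
The positive ratios $y_a:=P_{a-1}/P_a$ satisfy $y_a=u-x_a+q_a/y_{a+1}$.
Where $x<u$ this recursion contracts toward its positive fixed point as $a$ decreases, and where $x>u$ it does so as $a$ increases.
So $y_a$ is close to $\frac12(u-x+|z-u|)$ except when $a/N$ is near $0$, $\rho_2$, or one of the finitely many points where $x=u$.
Each step changes $\log\max(P_{a-1},P_a)$ by at most $C+\log(1+|x_a|)$, so by Lemma \ref{lem:apriori} these exceptions are negligible.
Since $P_{m-1}\leq CNP_m$, we obtain
\[
\tfrac1N\log P_m\to\log u+\int_u^\infty G\,dx-\int\log\frac{u-x+|z-u|}2\,d\omega_o.
\]
The function $1/|z-u|$ is harmonic with one pole on each axis.
Evaluating its Green representation at $o$ shows that the $u$-derivative of the limit is $G[u]$.
The limit is also $(1-\rho_2)\log u+o(1)$ as $u\to\infty$, so it equals $\Lambda(u)$.
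\end{proof}

Next we vary the surface.
A dot denotes the derivative in a smooth family, taken at a surface with straight wall.
It is computed at fixed $z$, except that $\dot\theta$ is computed at fixed $c$ and $\dot z$ at fixed $\zeta$.

\begin{proposition}
\label{prop:variation}
Let $U(p):=\dot\rho_2\Psi(p)+\int\dot\theta\,d\omega_p$.
Then $\dot G=U_x$ and $\dot c=\frac r2U_r$, and $\dot\Lambda(u)$ is the value of $U-\dot\rho_2\log q$ at $[u]$.
\end{proposition}

\begin{proof}
Put $U':=x\dot G+\dot c\log q-\dot\Phi$.
Then $dU'=\dot G\,dx+\dot c\,d\log q$, and $U'$ has the three stated properties.
So it suffices to prove $U'=U$.

The function $-U'$ is the derivative of $\Phi$ at fixed $(c,\tau)$.
Differentiating $\Phi_{\tau\tau}+(e^{\Phi_c})_c=0$ shows that $U'$ is harmonic, also at the branch points, and it equals $\dot\theta$ on the wall.
The formula for $dU'$ shows that $U'$ is bounded near the first axis and its tube end, and that $U'-\dot\rho_2\log q$ is bounded near the second axis and its tube end.
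At the free end, $U'-\dot\rho_2\log\frac12(|z|-x)$ has gradient $O(|z|^{-2})$ and tends to $0$ along the second axis.
So $U'-U$ is bounded and harmonic, and it vanishes on the wall and at the free end.
\end{proof}

From now on $u=1$ unless stated otherwise.
For straight walls, Proposition \ref{prop:variation} gives
\begin{equation}
\label{eq:dLambda}
d\Lambda=\rho_1\,dH-V\,d\rho_2.
\end{equation}
For $\alpha<1$, let $\Gamma_\rho$ be the image of $\omega_{[1]}$ under $c$.
For $y\in\R\cup\{\pm\infty\}$, define the \emph{flux of labels at most $y$} to be
\[
J_y=(J_{y,1},J_{y,2}):=\big(\omega_{[1]}\{x\leq y\},\ \omega_o\{x\leq y\}\big).
\]
The next corollary is the conservation law on which our lower bound rests.

\begin{corollary}
\label{cor:conserve}
Suppose that $\alpha<1$ and $\xi$ depend smoothly on $(s,t)$, that $\rho$ is a gradient, and that $H_s+V_t=0$.
Then $J_y$ is locally a gradient for every $y$.
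\end{corollary}

\begin{proof}
At the wall point $x=y$ we have $J_{y,2}=\rho_2-c$ and $(\log q)_r=1$.
So Proposition \ref{prop:variation} gives
\[
dJ_{y,2}=(1-\Psi_r)\,d\rho_2-\Theta_r\,dH.
\]
Reflection across the plate exchanges the roles of $o$ and $[1]$, and replaces $\Psi$ by $\log q-\Psi$.
It gives
\[
dJ_{y,1}=(1-\Psi_r)\,d\rho_1+\Theta_r\,dV.
\]
Hence $\partial_tJ_{y,1}-\partial_sJ_{y,2}=(1-\Psi_r)(\partial_t\rho_1-\partial_s\rho_2)+\Theta_r(H_s+V_t)=0$.
\end{proof}

\subsection{The Surface Tension}

\begin{proposition}
\label{prop:hessian}
For straight walls, $(\alpha,\xi)\mapsto(\rho_2,H)$ is a diffeomorphism onto $(0,1)\times\R$.
In these coordinates, and for $\alpha\neq1$, we have $\partial_H^2\Lambda>0$, while $\partial_{\rho_2}^2\Lambda$ has the sign of $\alpha-1$.
The set $\{\alpha<1\}$ is $\{H<H_*(\rho_2)\}$ for a function $H_*$ that decreases strictly from $\infty$ to $0$.
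\end{proposition}

\begin{proof}
Near a branch point, $\dot G+2\re(G_\zeta\dot z/z')$ is bounded, and $G_\zeta\neq0$.
If $\dot\rho_2=\dot H=0$ then $\dot G=0$, so $\dot z/z'$ has no pole.
The formula for $z$ then forces $\dot\alpha=\dot\xi=0$.
Hence our map is a local diffeomorphism.

By Lemma \ref{lem:potential}(a) we may use $(\alpha,\rho_2)$ as coordinates.
Fix $\rho_2$.
As $\alpha\to0$, Lemma \ref{lem:potential}(c,d) gives $\xi=O(R)$ and $H=\log|z_*|+o(1)\to-\infty$.
As $\alpha\to\infty$, Brownian motion from $o$ reaches the plate with probability at least $1-\rho_2$.
It must first be at least as far from the plate as the protruding mouth of the tube, so it hits a given bounded part of the plate with probability tending to $0$.
Thus $H\to\infty$, and the map is bijective.
For $\alpha=1$, translating the solid toward negative $x$ shrinks it.
By the maximum principle $L$ decreases with $x$, which gives the claim about $H_*$.

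Let $k:=L_\zeta/\Theta_\zeta$ at a branch point.
Comparing the poles in $\dot G=U_x$ and in its mirror image gives
\begin{equation}
\label{eq:rauch}
\dot H+k\dot\rho_2=-\frac{G_\zeta}{\Theta_\zeta}\dot z,\qquad
k\dot\rho_1-\dot V=-\frac{\tilde G_\zeta}{\Theta_\zeta}\dot z.
\end{equation}
Substituting \eqref{eq:dLambda}, we get
\[
\tilde G_\zeta/G_\zeta=k\,\partial_H^2\Lambda+\partial_H\partial_{\rho_2}\Lambda,\qquad
\partial_{\rho_2}^2\Lambda=k^2\,\partial_H^2\Lambda.
\]
By Hopf's lemma $k\neq0$.
It is imaginary for $\alpha<1$ by parity, and real for $\alpha>1$.
By Proposition \ref{prop:limit} and the convexity of $\Lambda_N$, we have $\partial_H^2\Lambda\geq0$ for every $u>0$.
So it remains to exclude $\partial_H^2\Lambda=0$.

For $\alpha>1$, this would make $\tilde G_\zeta/G_\zeta$ equal at the two branch points, contrary to Lemma \ref{lem:potential}(b).
For $\alpha<1$, we have $\partial_H^2\Lambda(u)=Y[u]$, where $Y:=\partial_H\Theta$.
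The harmonic functions $Y$, $\Theta_x$ and $L_x$ vanish on the wall and at the ends, and each has a simple pole at the branch point.
So $Y=a\Theta_x+bL_x$ with $(a,b)\neq0$, and the sets $\{Y>0\}$ and $\{Y<0\}$ are connected.
If $b=0$, then $Y[1]\neq0$ by Lemma \ref{lem:potential}(a).
If $b\neq0$, then $Y=bL_x$ has opposite signs on the two faces of the plate, so $\{Y<0\}$ reaches the wall or the free end.
A zero at $[1]$ would be a critical point with a negative sector between two positive ones.
Joining the positive sectors would enclose $\{Y<0\}$, a contradiction.
\end{proof}

It follows that $\rho$ is a coordinate on $\{\alpha<1\}$, with open image $\cE$.
The function $\sigma:=\Lambda-H\rho_1$ has gradient $-(H,V)$ and negative definite Hessian there.
Lemma \ref{lem:potential}(c,d) shows how $\cE$ approaches the boundary of the square.
If $\rho_2$ has a limit in $(0,1)$, then $R\to0$, $\xi=O(R)$ and $\rho_1\to0$.
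If $\rho_2\to1$, then again $\rho_1\to0$.
By symmetry, $\cE$ accumulates only on the two closed sides $\rho_1=0$ and $\rho_2=0$.

Put $\eta:=(1,1)-\rho$ and $\Pi:=\sigma-H\eta_1-V\eta_2$.
Define subsets of $\cE$ by
\[
\cU:=\{\Pi>0\},\qquad\cC:=\{\Pi=0\}.
\]

\begin{proposition}
\label{prop:phase}
The set $\cC$ is a smooth curve from $(1,0)$ to $(0,1)$ that meets each ray from $(1,1)$ into the square once, transversally.
It separates $\cU$ from the \emph{cone} of segments joining $\cC$ to $(1,1)$.
We have $\bar\sigma=\sigma$ on $\cU\cup\cC$, and $\bar\sigma$ is linear on each of these segments.
Moreover $\bar\sigma$ vanishes at the frozen slopes, and
\begin{equation}
\label{eq:legendre}
\bar\sigma(\rho)\geq\inf_H\big[\Lambda(\rho_2,H)-H\rho_1\big].
\end{equation}
\end{proposition}

\begin{proof}
The row in which no pipe moves gives $\Lambda\geq0$, and $\Lambda-H=\int_{-\infty}^1G[x]\,dx>0$.
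Counting possible rows shows that $\Lambda\to\max(0,H)$ as $\rho_2$ tends to $0$ or $1$.
So we may define
\[
F(H,V):=\max_{0\leq\rho_2\leq1}[\Lambda+V\rho_2],\qquad
\tilde\sigma(\rho):=\inf_{H,V}[F-H\rho_1-V\rho_2].
\]
The function $\tilde\sigma$ is concave and upper semicontinuous on a polygon, hence continuous.
It vanishes at the frozen slopes and satisfies \eqref{eq:legendre}, whose right side is $\sigma$ on $\cE$.

By Proposition \ref{prop:hessian}, $\Lambda$ is strictly concave in $\rho_2$ when $H\leq0$.
When $H>0$ it is strictly concave and then strictly convex.
So the maximum defining $F$ is attained at one endpoint alone, or at one point with $\alpha<1$, or at one such point together with $\rho_2=1$.
The last two cases correspond exactly to the points of $\cU$ and of $\cC$, and the last requires $H>0$.
Every interior slope is a subgradient of $F$.
Hence it lies in $\cU\cup\cC$, where $\tilde\sigma=\sigma$, or on a segment from $\cC$ to $(1,1)$ along which $\tilde\sigma$ is linear.
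Thus $\tilde\sigma=\bar\sigma$.

Transversality follows from $\eta\cdot\nabla\Pi=\eta^T(D^2\sigma)\eta<0$.
A ray meets $\cC$ at most once, because $\bar\sigma$ is strictly concave just beyond each intersection.
It meets $\cC$ at least once, because $\cE$ stays away from $(1,1)$.
The ends of $\cC$ are fixed by the way $\cE$ approaches the boundary.
\end{proof}

We also need fields that are not constant.
Let $\Lambda^+(\rho_2,\theta)$ be the upper limit of $\Lambda_N(\theta)$ as $N\to\infty$ and $m/N\to\rho_2$.
It is upper semicontinuous in $\rho_2$.
Let $\rho\in\cE$, and let $f$ be smooth and constant near $0$ and beyond a point just below $\rho_2$.
Bend the wall by $b=-\eps f'(c)$, and adjust $(\alpha,\xi)$ so that $\rho_2$ is unchanged and the field is $H+\eps f+O(\eps^2)$.
Propositions \ref{prop:limit} and \ref{prop:variation} give
\begin{equation}
\label{eq:tilt}
\Lambda^+(\rho_2,H+\eps f)=\Lambda+\eps\int f\,d\Gamma_\rho+o(\eps).
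\end{equation}
By the Lipschitz property, this holds for all smooth $f$.

\subsection{The Maximizer}
\label{sect:max}

Corollary \ref{cor:conserve} is of no use for slopes in the cone, so we must show that the maximizer avoids them.
An admissible $h$ has four nonnegative \emph{gaps}, one for each frozen slope:
\[
g_{00}:=h,\qquad g_{01}:=t-h,\qquad g_{11}:=h-s-t+1,\qquad g_{10}:=s-h.
\]
They decrease toward the northwest, southwest, southeast and northeast, respectively.
Their zero sets are the \emph{frozen regions}.

\begin{proposition}
\label{prop:maximizer}
The maximizer $h_\star$ is unique.
Let $\cL$ be the set where its gaps are all positive.
\begin{enumerate}
\item[(a)] On $\cL$, $h_\star$ is smooth and $H_s+V_t=0$. The map $\nabla h_\star:\cL\to\cU$ is a diffeomorphism.
\item[(b)] As $\nabla h_\star$ tends to a frozen slope, the corresponding gap tends to $0$. As it tends to a point of $\cC$, of the open side $\rho_1=0$, or of the open side $\rho_2=0$, we have $g_{11}\to0$, $t\to0$, or $s\to0$, respectively.
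\item[(c)] The four frozen regions are disjoint in the interior of $Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: smoothing.}
Fix a smooth probability density $\varphi$ with compact support in $(0,1)^2$, and put
\[
\sigma_\eps(\rho):=\int\bar\sigma((1-\eps)\rho+\eps\rho')\varphi(\rho')\,d\rho'-\eps|\rho|^2.
\]
Extend this to a smooth uniformly concave function on $\R^2$ with bounded Hessian.
Let $h_\eps$ maximize $\iint\sigma_\eps(\nabla h)$ with boundary values $st$.
Comparison with affine functions shows that its gaps are nonnegative.

By planar elliptic theory \cite{AIM09}, $h_\eps$ is smooth away from the corners and $\nabla h_\eps$ is quasiregular with reversed orientation.
Odd reflection shows that $\nabla h_\eps$ is continuous at the corners.
It maps the west, east, north and south sides of $Q$ into the sides $\rho_1=0$, $\rho_1=1$, $\rho_2=0$ and $\rho_2=1$.
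So it has degree $-1$ and is a homeomorphism between the open squares.
It is a diffeomorphism, since the local degree would have absolute value at least $2$ where the Hessian degenerates.

Its inverse is the gradient of the Legendre transform $\hat h_\eps$, which equals $\rho_1\rho_2$ on the boundary.
With $T:=-D^2\sigma_\eps$ and $Z:=D^2\hat h_\eps$, we have
\[
\tr(T^{-1}Z)=0,\qquad\iint|\det Z|\,d\rho=1.
\]
Pass to uniform limits $h_\star$ and $\hat h$.
By concavity, $h_\star$ is a maximizer.
On $\cU$, the linear equation makes $\hat h_\eps$ converge smoothly.
We now regard $(s,t)=\nabla\hat h$ and the gaps as functions of $\rho\in\cU$, and prove (b) for them.
Each gap is at most twice the $\ell^1$ distance from $\rho$ to its frozen slope, which settles the corners.

\emph{Step 2: the curve $\cC$.}
Let $g_\eps$ be the gap $g_{11}$ of $h_\eps$, as a function of $\rho$.
Then $\nabla g_\eps=-Z\eta$.
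As $T^{-1/2}ZT^{-1/2}$ is symmetric with trace zero, every vector $v$ satisfies
\[
|v\cdot\nabla g_\eps|^2\leq(v^TTv)\,\frac{\eta^TT\eta}{\det T}\,|\det Z|.
\]
The function $\bar\sigma$ is $C^1$ across $\cC$ and smooth up to $\cC$ on both sides.
On the cone its Hessian has rank one and kernel $\eta$.
So on compact subsets of $(0,1)^2$, $T$ is bounded and $T\geq c_0\,\eta^\perp\otimes\eta^\perp$ with $c_0>0$.
Here the term $\eps|\rho|^2$ absorbs the $O(\eps^2)$ error from averaging.
It follows that $\eta^TT\eta/\det T\leq1/c_0$.

Thus the $g_\eps$ are locally bounded in $W^{1,2}$.
They have no critical points, so they are equicontinuous by the Courant--Lebesgue lemma.
Inside the cone $\eta^TT\eta\to0$, so any limit is constant along each segment.
The constant is $0$ by the estimate at the corner $(1,1)$.
Hence $g_{11}\to0$ at $\cC$.

\emph{Step 3: the sides.}
Near a point of the open side $\rho_1=0$, use $z_*=\xi+iR$ as a coordinate.
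By \eqref{eq:rauch}, the forms
\[
k\,d\rho_1-dV\qquad\text{and}\qquad k\,d\hat h+(t\,dH-s\,dV)
\]
are multiples of $dz_*$.
The equation for $\hat h$ says that $t\,dH-s\,dV$ is closed.
So both $f=\rho_1$ and $f=\hat h$ solve $\operatorname{div}(|k|\nabla f)=0$.
The coefficient depends only on $R$, and has a finite positive limit as $R\to0$ by Lemma \ref{lem:potential}(d).
Hence $f_\xi$ is a solution too.
Caccioppoli's inequality and local boundedness give $R|f_\xi|\leq C\sup|f|$, with the supremum over a disc of radius $R/2$.
Now $0\leq\hat h\leq\rho_1\to0$, while $R|\partial_\xi\rho_2|$ is bounded below.
From $\partial_\xi\hat h=s\,\partial_\xi\rho_1+t\,\partial_\xi\rho_2$ we conclude that $t\to0$.
The other side is symmetric.

\emph{Step 4: conclusion.}
By (b), the image of $\nabla\hat h$ approaches all four sides of $Q$.
So $\nabla\hat h$ is a nonconstant limit of locally uniformly quasiconformal homeomorphisms, and as in Step 1 it is a diffeomorphism onto its image.
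Differentiating $h_\star=\rho\cdot\nabla\hat h-\hat h$ shows that its inverse is $\nabla h_\star$.
In particular the image lies in $\cL$.

Conversely, let $p\in\cL$.
By (b) there is a loop near $\partial\cU$ made of four arcs on which $g_{00}$, $g_{01}$, $g_{11}$ and $g_{10}$, in turn, are smaller than at $p$.
The images of these arcs avoid the southeast, northeast, northwest and southwest quadrants of $p$, respectively.
So the image of the loop winds around $p$, which proves (a).

Adjacent frozen regions can meet only on $\partial Q$.
If opposite ones met at an interior point, the connected set $\cL$ would lie in one quadrant of that point and could not approach all four sides.
This proves (c).
Finally, by strict concavity on $\cU$, any other maximizer has the same gradient on $\cL$.
So it equals $h_\star$ on $\overline\cL\cup\partial Q$, and then everywhere by (c) and the monotonicity of the gaps.
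\end{proof}

\subsection{The Upper Bound}

Rescale the pipes of a reduced BPD to paths in $Q$, and give each path mass $1/n$.
A \emph{flow} is a weak limit of such measures as $n\to\infty$.
A flow has an admissible height function $h$, and the exit rows and entry columns of its paths form a permuton.

Run each path at unit $\ell^1$ speed, and call the eastward component $v\in[0,1]$ of its velocity its \emph{direction}.
The occupation measure of position and direction has the form $dp\,\mu_p(dv)$, and $\nabla h=\int(v,1-v)\,d\mu_p$.
We encode a measure $\mu$ with $\int(v,1-v)\,d\mu=\rho$ by a measure $\Gamma_\mu$ on $[0,\rho_2]$.
Its distribution function is the convex curve obtained by adding up the vectors $(1-v,v)\,d\mu$ in order of increasing $v$.
Define
\[
\mathsf s(\mu):=\max\Big\{0,\ \inf_\theta\Big[\Lambda^+(\rho_2,\theta)-\int\theta\,d\Gamma_\mu\Big]\Big\},
\]
with $\mathsf s(\mu):=0$ if $\rho_2\in\{0,1\}$.
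By \eqref{eq:legendre}, $\mathsf s(\mu)\leq\bar\sigma(\rho)$.
By \eqref{eq:tilt}, equality at a slope $\rho\in\cU$ forces $\Gamma_\mu=\Gamma_\rho$.

\begin{proposition}
\label{prop:upper}
For each $\eps>0$, every flow has a neighborhood that contains at most $\exp n^2(\iint\mathsf s(\mu_p)\,dp+\eps)$ reduced BPDs of size $n$, for all large $n$.
\end{proposition}

\begin{proof}
\emph{Step 1: localizing.}
Paths are differentiable almost everywhere.
By the theorems of Egorov and Lebesgue, at almost every $p$ the blow-ups of the flow converge to the translation-invariant measure on straight lines with direction law $\mu:=\mu_p$.
By Vitali's theorem, it suffices to bound the number of fragments that can appear in a small rectangle around such a point.
If $\rho_2\in\{0,1\}$, the horizontal edges are almost all empty or almost all occupied, and the count is negligible.

Otherwise fix a smooth $\theta$, and take small parameters $\gamma\gg\gamma_1\gg\gamma_2\gg\gamma_3$.
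Use a rectangle with $N_0$ columns and $M=\gamma N_0$ rows.
Choose it and the neighborhood so small that, in the doubled rectangle, the pipes approximate the measure on lines to accuracy $\gamma_3$.
Cut the south and west sides into \emph{windows} of length $\gamma_1N_0$.
Cut $[0,1]$ into \emph{bins} of length at most $\gamma_2$ at points that are not atoms of $\mu$.

\emph{Step 2: erasing a few pipes.}
Erase the pipes that are not nearly straight, those whose direction is very close to a cut between bins, and those passing within $C\gamma_2N_0$ of the end of a window.
They number $o(N_0)$ as $\gamma_2,\gamma_3\to0$, so recording them costs a factor $e^{o(N_0^2)}$.
The remaining pipes cross at most once.
When two from different bins cross, the one with the larger direction is horizontal.
When two from the same bin cross, they entered through the same window, and the one that entered further northwest is horizontal.

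\emph{Step 3: passing to the cylinder.}
Add $M$ columns on each side.
Use nested hooks to lead the pipes on the west side down to the bottom, and those on the east side up to the top.
We obtain $M$ rows on a cylinder with $N=N_0+2M$ columns and $m=(\rho_2+O(\gamma))N$ pipes.
At the cost of a factor $e^{O(N)}$, fix the positions and bins of the pipes at the bottom.

Consider the colorings of these pipes by $1,\dots,m$ that increase from bin to bin, and decrease from west to east among the pipes of one bin in one window.
By Step 2, each such state makes all our fragments terms of $\bB(1)^M$.
Each term has weight $\exp NM(\int\theta\,d\Gamma_\mu+o(1))$ as the parameters tend to $0$.
Among these states, let $v$ minimize $\chi$.

\emph{Step 4: comparing top and bottom.}
Let $v'$ be the resulting state at the top of one fragment.
By translation invariance, $v$ and $v'$ contain nearly the same number of pipes from each bin in the columns of each south window.
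The same is true of the $2M$ added columns taken together, and these are consecutive on the cylinder.
So $v'$ becomes one of the states in Step 3 after moving $o(N)$ letters, rearranging each window, and rearranging the added columns.
By Lemma \ref{lem:harnack} and the choice of $v$,
\[
\log\chi(v')\geq\log\chi(v)-CN^2\gamma^2\log(1/\gamma).
\]
Since $\chi(\bB(1)^Mv)=e^{NM\Lambda_N(\theta)}\chi(v)$, the number of fragments is at most
\[
\exp NM\Big(\Lambda^+(\rho_2,\theta)-\int\theta\,d\Gamma_\mu+o(1)\Big).\qedhere
\]
\end{proof}

Call a flow \emph{optimal} if its height function is $h_\star$ and $\Gamma_{\mu_p}=\Gamma_{\nabla h_\star(p)}$ for almost every $p\in\cL$.
Every flow has $\iint\mathsf s(\mu_p)\leq\kappa$, with strict inequality unless it is optimal.
Compactness gives the following.

\begin{corollary}
\label{cor:upper}
There are at most $e^{\kappa n^2+o(n^2)}$ reduced BPDs of size $n$.
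If $\mathcal B_n$ are sets of reduced BPDs with $\limsup n^{-2}\log|\mathcal B_n|=\kappa$, then some optimal flow is a limit of their elements.
\end{corollary}

\subsection{The Lower Bound}
\label{sect:lower}

Fix labels $-\infty=y_0<y_1<\dots<y_k=\infty$.

\begin{lemma}
\label{lem:tiles}
Let $\rho\in\cU$ and $\eps>0$.
For all large $n_0$, there are at least $\exp n_0^2(\sigma(\rho)-\eps)$ square fragments of side $n_0$ whose pipes can be given $k$ colors with the following properties.
\begin{enumerate}
\item[(a)] When pipes of different colors cross, the larger color is horizontal.
\item[(b)] The height function of the $l$ largest colors is within $\eps n_0$ of an affine function of slope $J_{y_l}$.
\item[(c)] At most $n_0^2\big(\max_l(J_{y_l,2}-J_{y_{l-1},2})+\eps\big)$ crosses involve equal colors.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\theta\equiv H$ and $m=\lfloor\rho_2N\rfloor$, with $N$ large and $M$ much larger.
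The closed walks of $M$ rows have total weight $\tr\bB(1)^M=\exp NM(\Lambda+o(1))$.
To each walk attach the measure with mass $\lambda_a/M$ at $a/N$, where $\lambda_a$ is the winding number of pipe $a$.
Apply \eqref{eq:tilt} and the exponential Chebyshev inequality to finitely many functions $\pm f$.
This shows that most of the weight comes from walks whose measure is close to $\Gamma_\rho$.
Each of them has weight $\exp NM(H\rho_1+o(1))$, so there are $\exp NM(\sigma(\rho)-o(1))$ of them.

Fix the initial state and the colors crossing one vertical seam.
This loses a factor of at most $N!\,N^M$.
The remaining $M\times N$ rectangles can be chosen independently to tile the plane.
Merge the colors $a$ for which $a/N$ lies between the values of $c$ at the wall points $y_l$ and $y_{l-1}$.
Then (a) and (b) hold in large squares.
Part (c) holds because pipes $a$ and $b$ cross at most $\lambda_a+\lambda_b$ times in each rectangle.
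\end{proof}

\begin{proposition}
\label{prop:lower}
There are $e^{\kappa n^2-o(n^2)}$ BPDs of one size $n-o(n)$ that have excess $o(n^2)$.
\end{proposition}

\begin{proof}
Choose, in this order, small numbers $\delta$ and $\delta'$, a fine set of labels, a small $\eps$, and a small ratio $n_0/n$.
Error terms $o(\cdot)$ refer to these choices and to $n\to\infty$.
By Proposition \ref{prop:maximizer}(a,b), we may take $\delta'$ so small that almost every point with $g_{11}\geq\delta/2$ and some other gap at most $2\delta'$ satisfies
\begin{equation}
\label{eq:edge}
\rho_2>\delta\implies g_{01}<\delta,\qquad\rho_1>\delta\implies g_{10}<\delta.
\end{equation}

\emph{Step 1: assembling the blocks.}
Cut the $n\times n$ grid into blocks of side $n_0$.
Call a block \emph{good} if it meets each of the sets $\{g_{11}\geq\delta\}$, $\{g_{00}\geq\delta'\}$, $\{g_{01}\geq\delta'\}$ and $\{g_{10}\geq\delta'\}$.
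The good blocks lie in a compact subset of $\cL$, and they form an interval in each row and column.

Start from the height function $\lfloor nh_\star\rfloor$.
In each good block, insert any fragment from Lemma \ref{lem:tiles} for the slope at its center, leaving a margin of width $C\eps n_0$.
By compactness, finitely many nearby slopes suffice.
The slopes are bounded away from the boundary of the square, so Lipschitz extension fills in the margins.
Since $\bar\sigma$ vanishes on the frozen regions, this produces $e^{\kappa n^2-o(n^2)}$ BPDs $B$.

\emph{Step 2: coloring the good blocks.}
The region $\cL$ is simply connected.
By Corollary \ref{cor:conserve}, there are functions $\mathsf K_l$ on it with $\nabla\mathsf K_l=J_{y_l}(\nabla h_\star)$.
Color the pipes entering the union of good blocks in the proportions that these functions prescribe.
Run the sorting rule, and let $K_l$ be the resulting height functions.

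The inserted fragment carries its own solution of \eqref{eq:sort}, which is within $C\eps n_0$ of $n\mathsf K_l$ up to a constant.
So by Lemma \ref{lem:sort}(a), the error $K_l-n\mathsf K_l$ grows by at most $C\eps n_0$ across each block, and along each side where pipes enter.
Within a component, each block is reached from the southwest boundary in $O(n/n_0)$ such steps.
Hence the error is $O(\eps n)$, up to a constant on each component.

Jacobians are weakly continuous under uniform convergence with bounded gradients.
So by Lemma \ref{lem:sort}(c), the sorting rule makes $n^2\sum_l\iint\det(\nabla\mathsf K_l,\nabla\mathsf K_{l+1})+o(n^2)$ crossings.
By the same formula and Lemma \ref{lem:tiles}, that is also the number of cross tiles in the good blocks.
So only $o(n^2)$ of them become bumps.

\emph{Step 3: the southeast corner.}
Let $n':=n-\lceil2\delta n\rceil$.
Let $B'$ be the BPD of size $n'$ with height function $\max(h_B(i,j),\,i+j-n')$.
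The empty edges of $B$ form $n$ osculating paths, and $B'$ is obtained by filling in the $n-n'$ southeastern ones.
So $B\mapsto B'$ is at most $4^{n(n-n')}$-to-one.

The tiles whose northwest corner has $h_B>i+j-n'$ form a Young diagram $Y$.
Outside $Y$, all tiles of $B'$ are crosses.
Inside $Y$, the tiles are those of $B$, except that some blanks at outer corners become elbows.
Resolve the crosses of $Y$ as in Step 2 in the good blocks, and as bumps in the other blocks.
Keep the crosses outside $Y$.
There are $o(n^2)$ bumps in all.

Each pipe now goes straight north, passes through $Y$, and goes straight east.
So two pipes that cross outside $Y$ cross nowhere else.
Two pipes that keep their colors cross at most once inside $Y$.
A pipe can change color only by leaving the good blocks and returning.
By monotonicity of the gaps, it must then pass north into a block that misses $\{g_{00}\geq\delta'\}$.
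There is one such place in each column of blocks, and by \eqref{eq:edge} it has $\rho_2\leq\delta$ or $t\leq2\delta$.
So $o(n)$ pipes change color.
Each pipe meets at most $2n$ tiles, so all but $o(n^2)$ cross tiles of $B'$ yield distinct inversions.
Lemma \ref{lem:sort}(b) completes the proof.
\end{proof}

Let $w_n^\star$ be the most frequent type among these BPDs.
By Lemma \ref{lem:excess}, $\log\nu_{w_n^\star}\geq\kappa n^2-o(n^2)$.
Appending fixed points does not change $\nu_w$.
Together with Proposition \ref{prop:maximizer} and Corollary \ref{cor:upper}, this proves Theorem \ref{thm:rate}.

\subsection{The Permuton}

Let $\mathcal K$ be the set of Lipschitz functions $K$ on $Q$ such that $0\leq\nabla K\leq\nabla h_\star$ almost everywhere and, almost everywhere on $\cL$,
\[
aK_s-bK_t\leq\max_y\,(aJ_{y,1}-bJ_{y,2})\qquad\text{for all }a,b\geq0.
\]

\begin{proposition}
\label{prop:permuton}
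All optimal flows have the same permuton $\pi_\star$, and
\[
C_{\pi_\star}(s,t)=\min\{K(s,1):K\in\mathcal K,\ K(1,t)=t\}.
\]
\end{proposition}

\begin{proof}
Let $\pi_\star$ be a subsequential limit of $w_n^\star$.
By Corollary \ref{cor:upper}, it is the permuton of an optimal flow.

\emph{Step 1: $\pi_\star$ is extremal.}
Let $K\in\mathcal K$.
We claim that $n(K(p)-K(p'))\leq d_{B'}(np,np')+o(n)$ for the BPDs $B'$ of Section \ref{sect:lower}.
We check this block by block along a path, using $d_{B'}\geq d_B$.
In a good block it follows from Lemma \ref{lem:tiles}(b), since no colored height function drops by more than the cost of the path.
In a block that misses $\{g_{11}\geq\delta\}$, every north step costs $1$.
Consider any other block, apart from those near $(0,0)$ and $(1,1)$.
By \eqref{eq:edge} and Proposition \ref{prop:maximizer}(c), either $\rho_1\leq\delta$ throughout it or $\rho_2\leq\delta$ throughout it.
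In the first case $nK$ drops by at most $\delta n_0$.
In the second it drops by at most $\delta n_0$ more than $nh_\star$ does.
This proves the claim.

Lemma \ref{lem:sort}(b) now gives $C_{\pi_\star}(s,t)\leq K(s,1)$ whenever $K(1,t)=t$.
In any optimal flow, with permuton $\pi$, the height function of the paths entering west of column $t$ is such a $K$, and $K(s,1)=C_\pi(s,t)$.
This proves the formula, and shows that $C_{\pi_\star}\leq C_\pi$.
The same lemma gives
\begin{equation}
\label{eq:frozen}
C_{\pi_\star}=h_\star\quad\text{on }\{g_{11}=0\},
\end{equation}
because all tiles of $B'$ southeast of such a point are crosses.

\emph{Step 2: inversions.}
The number of crosses in a reduced fragment is the number of inversions of its boundary matching.
So at the blow-up points of Proposition \ref{prop:upper}, the density of crosses is determined by $\mu_p$.
On the frozen regions it is determined by the slope.
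Hence $\inv(\pi)=\inv(\pi_\star)$.

\emph{Step 3: increasing curves.}
By Lemma \ref{lem:strict}, it remains to show that $\pi_\star(\gamma)=0$ for each increasing curve $\gamma$.
In an optimal flow for $\pi_\star$, consider the paths whose endpoint data $(s,t)$ lie on $\gamma$.
They do not cross each other, so at almost every point they have a single direction.
On $\cL$, the measure $\mu_p$ has no atoms by Lemma \ref{lem:potential}(b).
So almost none of these paths visits $\cL$.

Let $\gamma'$ be the northwest boundary of $\{g_{11}=0\}$.
Fix $p\in\gamma'$.
A path passing northwest of $p$ has $(s,t)$ northwest of $p$.
By \eqref{eq:frozen} these two families have equal mass, so the converse holds for almost every path.
Let $p$ range over a countable dense set, and note that almost every path spends no time on $\gamma'$.
We find that almost every path with $g_{11}(s,t)>0$ spends positive time in $\{g_{11}>0\}$.

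Such a path visits $\cL$.
Indeed, it spends no time in $\{g_{00}=0\}$, travels north in $\{g_{01}=0\}$, and travels east in $\{g_{10}=0\}$.
By Proposition \ref{prop:maximizer}(c), it can leave the second region or enter the third only through $\cL$.
So $\pi_\star(\gamma\cap\{g_{11}>0\})=0$.
By \eqref{eq:frozen}, $\pi_\star$ has no mass southeast of $\gamma'$.
Finally, $\gamma\cap\gamma'$ lies in a horizontal or vertical line, which has mass zero.
\end{proof}

To obtain Theorem \ref{thm:permuton}, apply Corollary \ref{cor:upper} and Proposition \ref{prop:permuton} to the reduced BPDs of $w_n$, along any convergent subsequence.
To obtain Theorem \ref{thm:shape}, apply them to the reduced BPDs whose height function or permutation deviates from $h_\star$ or $\pi_\star$ by a fixed amount.
These have no optimal limit, so their growth rate is less than $\kappa$.
The description of $h_\star$ is contained in Propositions \ref{prop:phase} and \ref{prop:maximizer}.

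\section{Closing Remarks}

\subsection{Pattern Coefficients}

Gao's coefficients $c_u$ are defined by $\nu_w=\sum_uc_up_u(w)$.
In small sizes, the permutations maximizing $c_w$ usually maximize $\nu_w$ too \cite{Gao21,Den25}.
This agreement holds in the limit.

\begin{corollary}
Let $w_n$ maximize $c_w$ among permutations of size at most $n$.
Then $w_n\to\pi_\star$.
\end{corollary}

\begin{proof}
The defining identity gives $c_{w_n}\geq2^{-n}\max_{w\in S_n}\nu_w$.
By inclusion-exclusion, $c_{w_n}\leq2^n\nu_{u_n}$ for some pattern $u_n$ of $w_n$.
So $u_n$ has size $n-o(n)$ by Theorem \ref{thm:rate}, and it converges to $\pi_\star$ by Theorem \ref{thm:permuton}.
The same is then true of $w_n$.
\end{proof}

\subsection{Future Directions}

We have not found a closed form for $\kappa$, nor evaluated it numerically.
The proof of Proposition \ref{prop:maximizer} suggests a way to compute it.
The Legendre transform of $h_\star$ solves the linear equation $\operatorname{div}(|k|\nabla\hat h)=0$, vanishes on the two sides of $\cU$, and satisfies $\hat h+\eta\cdot\nabla_\rho\hat h=1$ on $\cC$.
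Solving this problem would test the prediction $\kappa/\log2<0.3$ of \cite{APP26}.
It would also be interesting to determine the singular part of $\pi_\star$, and to follow the limit shape of $\beta$-Grothendieck polynomials from $\beta=0$ to the solved case $\beta=1$.

\begin{thebibliography}{HKMRS13}

\bibitem[AIM09]{AIM09} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem[APP26]{APP26} D. Anderson, G. Panova and L. Petrov, \emph{Computation and sampling for Schubert specializations}, arXiv:2603.20104.

\bibitem[CKP01]{CKP01} H. Cohn, R. Kenyon and J. Propp, \emph{A variational principle for domino tilings}, J. Amer. Math. Soc. 14 (2001).

\bibitem[Den25]{Den25} H. Dennin, \emph{Pattern bounds for principal specializations of $\beta$-Grothendieck polynomials}, Algebr. Comb. 8 (2025); arXiv:2206.10017.

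\bibitem[FK94]{FK94} S. Fomin and A. N. Kirillov, \emph{Grothendieck polynomials and the Yang--Baxter equation}, Proceedings of FPSAC, 1994.

\bibitem[Gao21]{Gao21} Y. Gao, \emph{Principal specializations of Schubert polynomials and pattern containment}, European J. Combin. 94 (2021).

\bibitem[GK95]{GK95} A. Givental and B. Kim, \emph{Quantum cohomology of flag manifolds and Toda lattices}, Comm. Math. Phys. 168 (1995).

\bibitem[HKMRS13]{HKMRS13} C. Hoppen, Y. Kohayakawa, C. G. Moreira, B. R\'ath and R. M. Sampaio, \emph{Limits of permutation sequences}, J. Combin. Theory Ser. B 103 (2013).

\bibitem[KP22]{KP22} R. Kenyon and I. Prause, \emph{Gradient variational problems in $\R^2$}, Duke Math. J. 171 (2022).

\bibitem[Lam06]{Lam06} T. Lam, \emph{Affine Stanley symmetric functions}, Amer. J. Math. 128 (2006).

\bibitem[Lam08]{Lam08} T. Lam, \emph{Schubert polynomials for the affine Grassmannian}, J. Amer. Math. Soc. 21 (2008).

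\bibitem[LLS21]{LLS21} T. Lam, S. J. Lee and M. Shimozono, \emph{Back stable Schubert calculus}, Compos. Math. 157 (2021).

\bibitem[LM07]{LM07} L. Lapointe and J. Morse, \emph{A $k$-tableau characterization of $k$-Schur functions}, Adv. Math. 213 (2007).

\bibitem[LT18]{LT18} C. Lecouvey and P. Tarrago, \emph{Alcove random walks, $k$-Schur functions and the minimal boundary of the $k$-bounded partition poset}, arXiv:1801.08313.

\bibitem[MPP19]{MPP19} A. H. Morales, I. Pak and G. Panova, \emph{Asymptotics of principal evaluations of Schubert polynomials for layered permutations}, Proc. Amer. Math. Soc. 147 (2019).

\bibitem[MPPY25]{MPPY25} A. H. Morales, G. Panova, L. Petrov and D. Yeliussizov, \emph{Grothendieck shenanigans: permutons from pipe dreams via integrable probability}, Adv. Math. (2025).

\bibitem[MS16]{MS16} G. Merzon and E. Smirnov, \emph{Determinantal identities for flagged Schur and Schubert polynomials}, Eur. J. Math. 2 (2016).

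\bibitem[Rie03]{Rie03} K. Rietsch, \emph{Totally positive Toeplitz matrices and quantum cohomology of partial flag varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem[RS17]{RS17} N. Reshetikhin and A. Sridhar, \emph{Integrability of limit shapes of the six vertex model}, Comm. Math. Phys. 356 (2017).

\bibitem[Sta17]{Sta17} R. P. Stanley, \emph{Some Schubert shenanigans}, arXiv:1704.00851.

\bibitem[Sut70]{Sut70} B. Sutherland, \emph{Two-dimensional hydrogen bonded crystals without the ice rule}, J. Math. Phys. 11 (1970).

\bibitem[War90]{War90} R. S. Ward, \emph{Einstein--Weyl spaces and $SU(\infty)$ Toda fields}, Classical Quantum Gravity 7 (1990).

\bibitem[Wei18]{Wei18} A. Weigandt, \emph{Schubert polynomials, $132$-patterns, and Stanley's conjecture}, Algebr. Comb. 1 (2018).

\bibitem[Wei21]{Wei21} A. Weigandt, \emph{Bumpless pipe dreams and alternating sign matrices}, J. Combin. Theory Ser. A 182 (2021).

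\end{thebibliography}

\end{document}
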